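\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}

\title{The Optimal Error of Efficient Robust Gaussian Covariance Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
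We are given $N$ samples from a $d$-dimensional Gaussian, of which an adversary has replaced a fraction $\eps$, and we wish to estimate the covariance $\Sigma$. Li and Ye obtained error $O(\eps\log 1/\eps)$, for $\eps$ below an unspecified constant, in time $\Ot(T(N,d)\log\kappa)$. Here $T(N,d)$ is the cost of computing the empirical covariance and $\kappa$ is the condition number of $\Sigma$.

We determine the exact error that efficient estimators can attain for fixed $\eps$. For each integer $m\ge2$, a moment problem defines a curve $\beta_m(\eps)$. At every point of continuity of this curve, our algorithm uses $O(d^m)$ samples and has relative spectral error arbitrarily close to $\beta_m(\eps)$. No efficient statistical query algorithm does better, even with $d^{m+0.49}$ samples. For $m=2$ our runtime is still $\Ot(T(N,d)\log\kappa)$, so this speed costs no accuracy.

As $\eps\to0$ we have $\beta_m(\eps)\sim(m^{-2}+(m-1)^{-2})\,\eps\ln(1/\eps)$. Letting $m$ grow gives a polynomial-time approximation scheme for the information-theoretic minimax error, up to breakdown point $1/2$. Along the way we find the exact sample exponent of list-decodable covariance estimation.
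\end{abstract}

\section{Introduction}

A covariance estimator is robust if it stays accurate after an adversary rewrites a fraction $\eps$ of its input. We consider $N$ samples from a Gaussian $\cN(\mu,\Sigma)$ on $\R^d$, and we measure the error relative to $\Sigma$.

Without corruptions one uses the empirical covariance. Computing it takes one product of a $d\times N$ matrix with its transpose, whose cost we denote by $T(N,d)$.

With corruptions, the classical goal is to minimize the worst-case error at each level $\eps$~\cite{Hub64}. In particular one wants a high \emph{breakdown point}, the level at which this error becomes infinite. Classical estimators with these aims~\cite{Rou85,CGR18} take exponential time. Polynomial-time estimators appeared in~\cite{DKK16,LRV16}. After the work of~\cite{CDGW19}, Li and Ye~\cite{LY20} reached error $O(\eps\log1/\eps)$ in time $\Ot(T(N,d)\log\kappa)$, where $\kappa$ is the condition number of $\Sigma$.\footnote{$\Ot(g)$ hides factors polylogarithmic in $g$. We take $\kappa\ge2$.} Statistical query (SQ) lower bounds~\cite{DKS17} indicate that efficient algorithms cannot remove the logarithm.

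These results describe the error only up to an unspecified factor, and only for small $\eps$. Close to $\eps=1/2$, the available algorithm~\cite{IK22} uses the sum-of-squares hierarchy and $d^C$ samples for an unspecified $C$. So the classical question has stayed open for efficient estimators: \emph{what is the least error attainable at a given corruption level and sample size, and can it be attained in nearly-matrix multiplication time?}

We answer it for the relative spectral error, with hardness in the SQ model.

\begin{thm}[informal, see Theorems~\ref{thm:main} and~\ref{thm:lower}]
For each integer $m\ge2$ there is a nondecreasing function $\beta_m$ such that, for all but countably many $\eps$, error arbitrarily close to $\beta_m(\eps)$ is attainable in polynomial time from $O(d^m)$ samples. For $m=2$ the time is $\Ot(T(N,d)\log\kappa)$. Efficient SQ algorithms with sample size $d^{m+0.49}$ cannot attain any smaller error.
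\end{thm}

We also evaluate $\beta_m$ in three limits (Theorem~\ref{thm:curve}). For example, for small $\eps$ the optimal error is about $\frac54\eps\ln\frac1\eps$ with $d^2$ samples, and about $\frac{13}{36}\eps\ln\frac1\eps$ with $d^3$ samples.

The difficulty is that a filter removes a point only when its score is far above that of a typical inlier. It therefore bounds the moments of the data only up to a constant factor. We need the factor $1+\delta$, and this cannot always be had without discarding many inliers. Our main tool, Lemma~\ref{lem:dir}, is a version of quantum entropy scoring~\cite{DHL19} that subtracts a correction built from the score polynomial itself. The correction pays for the points that cannot safely be removed. The result is a dichotomy for each direction $v$. Either the moments of the inliers along $v$ are dominated by Gaussian moments, with factor $1+\delta$, or the gradient of a score polynomial at a random point is correlated with $v$.

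The algorithm has three phases. The first finds an estimate that is accurate except in a bounded number of unknown directions, where it may be far too large. The second uses the dichotomy to find those directions. The third uses it again to build a subspace of bounded dimension, outside of which the low moments of the data carry no useful information. It then solves a minimax problem in that subspace. Every covariance that this minimax problem allows corresponds to an SQ-hard instance, which is why the bounds meet.

\subsection{Related work}

Ivkov and Kothari~\cite{IK22} treat any inlier fraction $\alpha$, with $d^{\poly(1/\alpha)}$ samples and a list of $2^{\poly(1/\alpha)}$ candidates. Diakonikolas et al.~\cite{DKL23} give a spectral algorithm with a one-sided guarantee. Our first phase is a fast version of their approach, built on~\cite{DHL19,CDGW19,LY20}. Mean estimation near the breakdown point is studied in~\cite{CSS24}, and covariance estimation from $o(d^2)$ samples when $\eps=o(1)$ in~\cite{DHPT25}.

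Hidden-direction instances and their construction by moment matching are due to~\cite{DKS17}. That paper and~\cite{DKK18} also improve on the filter by treating a small subspace by brute force. We analyze hard instances by the moment argument of~\cite{BBH21}. Locating a subspace through gradients of a polynomial, and growing one by conditioning, are ideas from supervised learning~\cite{DKK21,DIKZ25}. Christoffel functions are used for robust halfspace learning in~\cite{Li26}. In form, our result resembles Raghavendra's theorem for constraint satisfaction~\cite{Rag08}: one algorithm is optimal because its worst cases can be turned into hard instances.

\section{Formal Problem Statement and Our Results}

\paragraph{The $\eps$-corruption model}
Clean samples $X_1,\dots,X_N$ are drawn independently from $\nu=\cN(\mu,\Sigma)$. An adversary sees them and produces $x_1,\dots,x_N$, with $x_i=X_i$ for all $i$ in a set $G$ of size at least $\alpha N$, where $\alpha=1-\eps$. The algorithm receives the $x_i$ and an upper bound $\kappa$ on the condition number of $\Sigma$.

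An \emph{SQ algorithm with sample size $n$} instead asks for expectations of functions $f:\R^d\to[0,1]$, under a distribution within total variation distance $\eps$ of $\nu$. Each answer may be off by $n^{-1/2}$.

\paragraph{Spectral and Mahalanobis distance}
Let $\Delta(S,\Sigma)$ be the least $b$ with $e^{-b}\Sigma\preceq S\preceq e^b\Sigma$. For a set $\cF$ of positive definite matrices let $\rad\cF=\inf_S\sup_{\Sigma\in\cF}\Delta(S,\Sigma)$, with $\rad\emptyset=0$. We call $\cN(\mu,\Sigma)$ \emph{$R$-close} to $\cN(\mu',H)$ if
\[
\|H^{-1/2}(\mu-\mu')\|\le R\qquad\text{and}\qquad\|H^{-1/2}\Sigma H^{-1/2}-I\|_F\le R .
\]
Two Gaussians are \emph{$R$-equivalent} if each is $R$-close to the other. Being $O(1)$-equivalent is the same as having total variation distance $1-\Omega(1)$.

\paragraph{The optimal error}
The next definition lists the covariances that remain possible if one sees a subspace completely, and sees only $2m$ moments in one more direction. We write $\gamma$ for the standard Gaussian measure in any dimension.

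\begin{definition}\label{def:beta}
Let $Q$ be a distribution on $\R^r$, $r\ge0$. A distribution $P$ of $(y,z)\in\R^r\times\R$ is an \emph{extension} of $Q$ if $y\sim Q$, $\chi^2(P,Q\times\gamma)<\infty$, and $\E[z^j\mid y]=\E_\gamma z^j$ for all $j\le2m$. Let $\cF_m(Q,\eps)$ be the set of covariances of nondegenerate Gaussians on $\R^{r+1}$ within total variation distance $\eps$ of an extension of $Q$. Define
\[
\beta_m(\eps)=\sup_{r,Q}\ \rad\cF_m(Q,\eps).
\]
\end{definition}

Let $\beta_\infty(\eps)$ be the supremum, over $r$ and $Q$, of the radius of the set of covariances of Gaussians within distance $\eps$ of $Q$ itself. This is the minimax error, in the worst dimension, with unlimited samples and time. Finally, put
\[
\alpha_k=\frac{2\cdot4\cdots(2k)}{3\cdot5\cdots(2k+1)}\sim\sqrt{\frac{\pi}{4k}},\qquad
\eps_m=\min\{\tfrac12,\,1-\alpha_{\lfloor m/2\rfloor}\},\qquad
\cT=\begin{cases}T(N,d),&m=2,\\ Nd^m,&m\ge3.\end{cases}
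\]

\subsection{Our Main Results}

\begin{thm}[Main Theorem]\label{thm:main}
Fix an integer $m\ge2$ and $\eps,\eta>0$ with $\eps+\eta<\eps_m$. There are a constant $C$ and an algorithm that takes $N\ge Cd^m$ $\eps$-corrupted samples, runs in time $\Ot(\cT\log\kappa)$, and with probability $1-O(1/d)$ outputs $\widehat\Sigma$ with
\[
\Delta(\widehat\Sigma,\Sigma)\le\beta_m(\eps+\eta)+\eta .
\]
\end{thm}

The first two phases give a Mahalanobis guarantee, and they work even when most points are outliers.

\begin{thm}\label{thm:list}
Fix $m\ge2$ and $\alpha=1-\eps>\alpha_{\lfloor m/2\rfloor}$. There are a constant $C$ and an algorithm that takes $N\ge Cd^m$ $\eps$-corrupted samples, runs in time $\Ot(\cT\log\kappa)$, and outputs at most $\lfloor1/\alpha\rfloor$ Gaussians. With probability $0.99-O(1/d)$, one of them is $C$-equivalent to $\nu$. If $\alpha>1/2$, the probability is $1-O(1/d)$.
\end{thm}

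\begin{thm}[Lower bounds]\label{thm:lower}
In each case below there is $c>0$ such that no SQ algorithm with sample size $d^a$ and $2^{d^c}$ queries performs the task, even for $\kappa=O(1)$.
\begin{enumerate}
\item For $a<m+\frac12$ and $b<\beta_m(\eps)$: attain $\Delta(\widehat\Sigma,\Sigma)\le b$ with probability $1-o(1)$.
\item For $k\ge1$, $\alpha\le\alpha_k$ and $a<2k+2$: with probability $\Omega(1)$, output $O(1)$ matrices of which one has $\Delta(\widehat\Sigma,\Sigma)=O(1)$.
\end{enumerate}
\end{thm}

\begin{thm}[The curve]\label{thm:curve}
Let $m\ge2$.
\begin{enumerate}
\item $\beta_\infty(\eps)\le\beta_m(\eps)\le\beta_\infty(\eps+2\alpha_{\lfloor m/2\rfloor})$.
\item $\beta_m(\eps)$ is finite if and only if $\eps<\eps_m$.
\item $\beta_m(\eps)=\big(\frac1{m^2}+\frac1{(m-1)^2}+o(1)\big)\,\eps\ln\frac1\eps$ as $\eps\to0$.
\end{enumerate}
\end{thm}

Some comments follow.

First, $\beta_m$ is nondecreasing. So as $\eta\to0$, the bound of Theorem~\ref{thm:main} tends to the lower bound $\beta_m(\eps)$ for all but countably many $\eps$.

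Second, taking $m=O(1/\eta^2)$ gives error $\beta_\infty(\eps+\eta)+\eta$ in polynomial time whenever $\eps+\eta<1/2$. This is an approximation scheme for the classical minimax problem.

Third, the exponent in Theorem~\ref{thm:list} is exact. For $k\ge2$ and $\alpha_k<\alpha\le\alpha_{k-1}$ it equals $2k$, which is asymptotic to $\pi/(2\alpha^2)$. In particular the breakdown point is $1/3$ with $d^2$ samples, $7/15$ with $d^4$ samples, and $1/2$ with $d^6$ samples.

Finally, we note the limits of these results. The parameters $m,\eps,\eta$ are fixed, and the hidden constants are very large functions of them. When $\eps$ tends to zero with $d$ one should still use~\cite{LY20}, and the error in~\cite{IK22} depends better on $\alpha$ than our $C$. The exact error is for the spectral distance. For the Mahalanobis distance we determine only when it is bounded. The lower bounds apply to SQ algorithms and not to all algorithms.

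\section{Mathematical Preliminaries}

\subsection{Notation}
Constants may depend on $m,\eps,\eta$, and $d$ is large in terms of them. We put $k=\lfloor m/2\rfloor$ and let $X\sim\nu$. For $w\in[0,1]^N$ let $|w|=\frac1N\sum_iw_i$ and $|w|_G=\frac1N\sum_{i\in G}w_i$. To \emph{standardize} a Gaussian is to change coordinates so that it becomes $\gamma$; we keep the names $x_i,\mu,\Sigma$ afterwards.

We count arithmetic operations, and charge $O(d^3)$ for a $d\times d$ eigendecomposition. As in~\cite{LY20}, a matrix product with dimensions $d,d,N$ in any order costs $O(T(N,d))$. So in time $O(\cT)$ we can evaluate a polynomial of degree $m$ at all $x_i$, or compute all weighted moments up to degree $m$.

The lemmas of this section are proved in Appendix~\ref{app:prelim}.

\subsection{Polynomials of Gaussians}
Let $h_j$ be the orthonormal Hermite polynomials. Let $\phi(x)$ be the vector of multivariate orthonormal Hermite polynomials of degree at most $m$. We use hypercontractivity freely: all $L^p(\gamma)$ norms of a polynomial of bounded degree are comparable, for bounded $p$.

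\begin{lemma}\label{lem:transfer}
If $\nu$ is $R$-close to $\gamma$ and $\deg f\le2m$, then $\E_\nu f^2\le O_m((1+R)^{4m})\,\E_\gamma f^2$.
\end{lemma}

\begin{lemma}\label{lem:chris}
Let $K(z,t)=\sum_{j\le2k}h_j(z)h_j(t)$ and $q_t(z)=K(z,t)/K(t,t)$. For all real $t$ and $z$,
\[
\E_\gamma q_t^2=\frac1{K(t,t)}\le\frac1{K(0,0)}=\alpha_k,\qquad q_t(z)^2\ge1-O_k(|z-t|).
\]
\end{lemma}

\begin{lemma}\label{lem:complete}
Suppose that a linear functional on univariate polynomials of degree at most $2m$ is positive on nonzero squares. Then it is integration against a finite positive combination of Gaussians of variance less than $1$.
\end{lemma}

\subsection{Sketched Quantum Entropy Scores}
The next lemma is matrix multiplicative weights, sketched as in~\cite{DHL19,LY20}. It fails with probability $1/\poly(N\log\kappa)$, for a polynomial of our choice, and we ignore this event from now on.

\begin{lemma}\label{lem:mmw}
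Fix a constant $\zeta>0$, a bound $\lambda$, and a set of at most $N^2$ vectors $\psi\in\R^D$, where $D\le N$. There is a procedure with $t_0=O(\log N)$ rounds. In round $t$ it outputs a matrix $J_t$ with $O(\log(N\log\kappa))$ rows and $\|J_t\|_F=1$, and then receives a symmetric $M_t$ with $\|M_t\|\le\lambda$. There are matrices $U_t\succeq0$ of trace $1$ such that
\begin{enumerate}
\item $\frac1{t_0}\sum_tM_t\preceq\big(\frac1{t_0}\sum_t\langle U_t,M_t\rangle+2\zeta\lambda\big)I$;
\item $\psi^\top U_t\psi\le(1+\zeta)\|J_t\psi\|^2$ for every $\psi$ in the set;
\item if $D=\dim\phi$, then $\E_\gamma(\|J_t\phi\|^2-\phi^\top U_t\phi)^2\le\zeta^2$.
\end{enumerate}
The cost is $\poly\log(N\log\kappa)$ matrix-vector products with the $M_t$.
\end{lemma}

We also need a coarse filter. Since outliers may be the majority, it sometimes has to guess.

\begin{lemma}\label{lem:filter}
Fix constants $B,b,\rho>0$. Let $\psi_i$ be $\phi(x_i)$ or $(x_i,x_ix_i^\top)$. Suppose $\frac1N\sum_{i\in G}(\psi_i-\psi^*)(\psi_i-\psi^*)^\top\preceq BI$, where $\|\psi^*\|\le N$. Given $w$, the algorithm \textsc{Filter} runs in time $\Ot(\cT)$ and returns $0\le w'\le w$ with $|w-w'|_G\le\rho|w-w'|$, in either of two modes.
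\begin{enumerate}
\item If $\psi^*=0$, then $\frac1N\sum_iw'_i\psi_i\psi_i^\top\preceq O(1)I$.
\item If $\psi^*$ is unknown and $|w|_G-\rho|w|\ge b$, then the $w'$-weighted mean of the $\psi_i$ is within $O(1)$ of $\psi^*$. In this mode the algorithm makes guesses, and the conclusions hold if they are all right. Each guess removes mass at least $b/4$, and is right with conditional probability at least $b/2$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:list}}

Here we state the guarantee of each phase and combine them. The proofs of the individual statements are in the appendices.

\subsection{Deterministic Regularity Conditions}
Let $\nu_N$ be the empirical distribution of the clean samples. The constant $\xi>0$ below is chosen last, small in terms of all other constants.

\begin{assumption}\label{as:reg}
\emph{(R1)} $\E_{\nu_N}f^2\le2\E_\nu f^2$ for every polynomial $f$ of degree at most $m$.

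\emph{(R2)} Let $E$ be the solution set of at most $1/\xi$ inequalities of degree at most two. Then $|\nu_N(E)-\nu(E)|\le\xi$.

\emph{(R3)} For every such $E$, every $\theta>0$, and every sum $s$ of squares of polynomials of degree at most $m$,
\[
\nu_N(E\cap\{s>(1+\xi)\theta\})\le\nu(E\cap\{s>\theta\})+\xi .
\]
\end{assumption}

\begin{lemma}\label{lem:reg}
If $N\ge C(m,\xi)d^m$, then Assumption~\ref{as:reg} holds with probability $1-O(1/d)$.
\end{lemma}

These conditions are affine invariant, and we assume them from now on. A univariate Gaussian with constant mass in $[-1,1]$ has bounded mean and variance. So (R2) gives, for affine $\ell:\R^d\to\R$ and constant $a\ge2\xi$,
\begin{equation}\label{eq:slab}
\nu_N(|\ell|\le1)\ge a\quad\Longrightarrow\quad\E\,\ell(X)^2=O_a(1).
\end{equation}

\subsection{Finding Informative Directions}
Suppose $\nu$ is $R$-close to $\gamma$, and let $W$ be a subspace. A \emph{cell} $C$ is the set of points whose projection on $W$ lies in a given box. Let $I_C=\{i:x_i\in C\}$ and $p_C=|I_C|/N$.

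\begin{definition}
A unit vector $v\perp W$ is \emph{$\delta$-tame} on $C$ if there are weights $w_i\in[0,1]$, $i\in G\cap I_C$, such that for all univariate $q$ of degree at most $m$,
\[
\sum_i(1-w_i)\le\delta|I_C|,\qquad\sum_iw_i\,q(v\cdot x_i)^2\le(1+\delta)|I_C|\,\E_\gamma q^2 .
\]
\end{definition}

\begin{lemma}\label{lem:dir}
For $C_0\ge1$ and $0<\delta<1$ there is $c=c(m,C_0,\delta)>0$ with the following property. Suppose that $\dim W$, $R$ and $1/p_C$ are bounded by constants, and that
\begin{equation}\label{eq:cell}
\E[f(X_{W^\perp})^2\,\mathbf 1_C(X)]\le C_0\,p_C\,\E_\gamma f^2\qquad\text{whenever }\deg f\le2m .
\end{equation}
The algorithm \textsc{Direction} runs in time $\Ot(\cT)$ and outputs a unit vector $u\perp W$. For every unit $v\perp W$ that is not $\delta$-tame on $C$, we have $\Pr[(u\cdot v)^2\ge c]\ge c$.
\end{lemma}

It is essential for the third phase that $c$ does not depend on $\dim W$ or $p_C$.

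\subsection{Algorithm Description}

\begin{theorem}[First Phase]\label{thm:one}
For any fixed $\alpha>0$, in time $\Ot(\cT\log\kappa)$ and with probability $\Omega(1)$, we can find $\cN(\mu',H)$ such that $\nu$ is $O(1)$-close to it and $H\preceq O(d^2\kappa)\Sigma$.
\end{theorem}

\begin{theorem}[Second Phase]\label{thm:two}
Suppose that $\alpha>\alpha_k$, that $\nu$ is $O(1)$-close to $\gamma$, and that $\Sigma\succeq I/\Lambda$ with $\Lambda=O(d^2\kappa)$. In time $\Ot(\cT\log\kappa)$ and with probability $\Omega(1)$, we can find a Gaussian that is $O(1)$-equivalent to $\nu$.
\end{theorem}

\begin{theorem}[Third Phase]\label{thm:three}
Suppose that $\nu$ is $O(1)$-equivalent to $\gamma$ and that $\beta_m(\eps+\eta)<\infty$. In time $\Ot(\cT)$ and with probability $1-O(1/d)$, we can find $\widehat\Sigma$ with $\Delta(\widehat\Sigma,\Sigma)\le\beta_m(\eps+\eta)+\eta$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
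Run the first phase, standardize its output, and run the second phase. Repeat this $n=O(1)$ times. With probability $0.99$ we obtain densities $g_1,\dots,g_n$ of which one, say $g_1$, is $R$-equivalent to $\nu$. Here $R=O(1)$ and $R\ge1$.

Call $i,j$ \emph{far} if $\int\sqrt{g_ig_j}\le b$, for a small constant $b$. If the Gaussians are $\cN(\mu_i,H_i)$, and $\lambda_l$ are the eigenvalues of $H_i^{-1}H_j$, then
\[
-\ln\int\sqrt{g_ig_j}=\frac14(\mu_i-\mu_j)^\top(H_i+H_j)^{-1}(\mu_i-\mu_j)+\frac12\sum_l\ln\frac{1+\lambda_l}{2\sqrt{\lambda_l}} .
\]
So a pair that is not far is $O(1)$-equivalent.

Let $E_i=\{x:g_i(x)>g_j(x)\text{ for all $j$ far from $i$}\}$. Its complement has $g_i$-measure at most $nb$. With $c=1/(2R)$, a Gaussian integral gives $\int\nu^{1+c}g_1^{-c}=O_R(1)$. By H\"older's inequality, $\nu(E_1^c)=O_R((nb)^{c/(1+c)})$. For small $b$, (R2) then shows that $E_1$ contains more than $N/(\lfloor1/\alpha\rfloor+1)$ data points.

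Among the indices $i$ whose set $E_i$ contains this many points, output a maximal pairwise far family. Its sets are disjoint, so it has at most $\lfloor1/\alpha\rfloor$ members. By maximality one member is not far from $g_1$, and so it is $O(1)$-equivalent to $\nu$.

If $\alpha>1/2$, repeat everything $O(\log d)$ times. Return an output that is $C'$-equivalent to more than half of the outputs, for a suitable constant $C'$. This succeeds whenever most repetitions do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\eps<\eps_m$, Theorem~\ref{thm:list} returns a single Gaussian. Standardize it and run the third phase. Theorem~\ref{thm:three} applies because $\beta_m(\eps+\eta)$ is finite, by Theorem~\ref{thm:curve}.
\end{proof}

\begin{thebibliography}{DKK+21}\small
\bibitem[Akh65]{Akh65} N. I. Akhiezer. \emph{The Classical Moment Problem}. Oliver and Boyd, 1965.
\bibitem[AK16]{AK16} S. Arora and S. Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{J. ACM}, 2016.
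\bibitem[BBH+21]{BBH21} M. Brennan, G. Bresler, S. Hopkins, J. Li, and T. Schramm. Statistical query algorithms and low-degree tests are almost equivalent. COLT 2021.
\bibitem[CDGW19]{CDGW19} Y. Cheng, I. Diakonikolas, R. Ge, and D. Woodruff. Faster algorithms for high-dimensional robust covariance estimation. arXiv:1906.04661.
\bibitem[CGR18]{CGR18} M. Chen, C. Gao, and Z. Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. arXiv:1506.00691.
\bibitem[CSS24]{CSS24} H. Chen, D. N. Sridharan, and D. Steurer. Outlier-robust mean estimation near the breakdown point via sum-of-squares. arXiv:2411.14305.
\bibitem[DHL19]{DHL19} Y. Dong, S. Hopkins, and J. Li. Quantum entropy scoring for fast robust mean estimation and improved outlier detection. NeurIPS 2019.
\bibitem[DHPT25]{DHPT25} I. Diakonikolas, S. Hopkins, A. Pensia, and S. Tiegel. SoS certificates for sparse singular values and their applications. arXiv:2412.21203.
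\bibitem[DIKZ25]{DIKZ25} I. Diakonikolas, G. Iakovidis, D. Kane, and N. Zarifis. Robust learning of multi-index models via iterative subspace approximation. arXiv:2502.09525.
\bibitem[DKK+16]{DKK16} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, and A. Stewart. Robust estimators in high dimensions without the computational intractability. FOCS 2016.
\bibitem[DKK+18]{DKK18} I. Diakonikolas, G. Kamath, D. Kane, J. Li, A. Moitra, and A. Stewart. Robustly learning a Gaussian: getting optimal error, efficiently. arXiv:1704.03866.
\bibitem[DKK+21]{DKK21} I. Diakonikolas, D. Kane, V. Kontonis, C. Tzamos, and N. Zarifis. Agnostic proper learning of halfspaces under Gaussian marginals. COLT 2021.
\bibitem[DKL+23]{DKL23} I. Diakonikolas, D. Kane, J. Lee, A. Pensia, and T. Pittas. A spectral algorithm for list-decodable covariance estimation in relative Frobenius norm. arXiv:2305.00966.
\bibitem[DKS17]{DKS17} I. Diakonikolas, D. Kane, and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. arXiv:1611.03473.
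\bibitem[GJ95]{GJ95} P. Goldberg and M. Jerrum. Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers. \emph{Machine Learning}, 1995.
\bibitem[Hub64]{Hub64} P. Huber. Robust estimation of a location parameter. \emph{Ann. Math. Statist.}, 1964.
\bibitem[IK22]{IK22} M. Ivkov and P. Kothari. List-decodable covariance estimation. arXiv:2206.10942.
\bibitem[Li26]{Li26} X. Li. The Christoffel degree of robust halfspace learning. arXiv:2606.17215.
\bibitem[LRV16]{LRV16} K. Lai, A. Rao, and S. Vempala. Agnostic estimation of mean and covariance. FOCS 2016.
\bibitem[LY20]{LY20} J. Li and G. Ye. Robust Gaussian covariance estimation in nearly-matrix multiplication time. arXiv:2006.13312.
\bibitem[Rag08]{Rag08} P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
\bibitem[Rou85]{Rou85} P. Rousseeuw. Multivariate estimation with high breakdown point. \emph{Mathematical Statistics and Applications}, 1985.
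\bibitem[Tik18]{Tik18} K. Tikhomirov. Sample covariance matrices of heavy-tailed distributions. arXiv:1606.03557.
\end{thebibliography}

\appendix

\section{Proofs of the Preliminary Lemmas}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
The Hermite moment tensors of $\nu$ have generating function $\exp(\mu\cdot z+z^\top(\Sigma-I)z/2)$. So the tensor of order $j$ is a sum of $O_j(1)$ tensor products of $\mu$ and $\Sigma-I$, and has Frobenius norm $O_j((1+R)^j)$. Expanding $f^2$ in the Hermite basis gives $\E_\nu f^2\le O_m((1+R)^{4m})(\E_\gamma f^4)^{1/2}$. Now use hypercontractivity.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chris}]
Orthonormality gives $\E_\gamma q_t^2=1/K(t,t)$. Also $K(0,0)=\sum_{j\le k}\frac{(2j-1)!!}{(2j)!!}=1/\alpha_k$. We show that the even function $F(t)=K(t,t)$ is nondecreasing for $t\ge0$.

Let $n=2k+1$ and $y=h_n$, so that $y''=ty'-ny$. The Christoffel--Darboux formula gives $F=y'^2-yy''$. Differentiating,
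\[
F'=tF-yy'=ty'^2-(t^2+1)yy'+nty^2,\qquad F''=tF'-2yy''.
\]
Put $t_\pm=\sqrt n\pm\sqrt{n-1}$. On $[t_-,t_+]$ we have $(t^2+1)^2\le4nt^2$, so $F'\ge0$. All zeros of $h_1,\dots,h_{2k}$ are below $2\sqrt{n-1}$, so $F$ increases beyond $t_+$.

Next, $y'$ is a multiple of $h_{2k}$, hence of $\prod_{i\le k}(1-t^2/t_i^2)$. Here $\sum_it_i^{-2}=k$, because $h_{2k}''(0)=-2kh_{2k}(0)$. So $y'$ has constant sign and decreasing modulus on $[0,k^{-1/2})$, which contains $[0,t_-]$. As $y(0)=0$, we get $yy''\le0$ there. Thus $(F'e^{-t^2/2})'\ge0$ on $[0,t_-]$. Since $F'(0)=0$, again $F'\ge0$.

Finally, $q_t(t)=1$. From $h_j'=\sqrt j\,h_{j-1}$ and Cauchy--Schwarz, $|q_t^{(i)}(t)|\le(2k)^{i/2}$. Taylor's formula gives the last claim for $|z-t|\le1$, and otherwise it is trivial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Compose the functional with $\exp(-\frac s2\frac{d^2}{dz^2})$. For small $s>0$ the result is still positive on nonzero squares. By the truncated Hamburger theorem~\cite[Chapters 1--2]{Akh65}, it is integration against a finitely supported positive measure. Convolve this measure with $\cN(0,s)$.
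\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mmw}]
Let $A_t=\frac{\zeta}{2\lambda}\sum_{j<t}M_j$ and $U_t=e^{2A_t}/\tr e^{2A_t}$. Item 1 is the usual regret bound~\cite{AK16}, with $t_0=\lceil\zeta^{-2}\ln D\rceil$.

Let $\zeta'$ be a small constant. Since $\|A_t\|=O(\log N)$, a Taylor polynomial $P$ of degree $O(\log N)$ approximates $e^{A_t}$ within a factor $1\pm\zeta'$. Let $J_t$ be $\Xi P(A_t)$ normalized in Frobenius norm, where $\Xi$ is a fresh Gaussian matrix with $O(\log1/p)$ rows. For each fixed $\psi$, chi-square concentration gives $\|J_t\psi\|^2=(1\pm O(\zeta'))\psi^\top U_t\psi$, except with probability $p$. Take $p=1/\poly(N\log\kappa)$. A union bound gives item 2.

By Markov's inequality, with probability $1-\sqrt p$ the same estimate holds for $\psi=\phi(x)$ outside a set of $\gamma$-measure $\sqrt p$. Both polynomials in item 3 are averages of squares of unit-norm polynomials, so they have bounded $L^4$ norm. Their $L^2$ distance is therefore $O(\zeta'+p^{1/8})$.
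\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:filter}]
We describe the second mode. Let $V(w)=\frac1N\sum_iw_i(\psi_i-\bar\psi)(\psi_i-\bar\psi)^\top$, where $\bar\psi$ is the weighted mean. This matrix is monotone in $w$. First remove all points with $\|\psi_i\|>2N$. None is in $G$, and afterwards $V(w)\preceq4N^2I$.

We show how to pass from $V(w)\preceq\lambda I$ to $V(w)\preceq\lambda I/2$, for $\lambda$ above a constant. In every step at most a $\rho$-fraction of the removed mass will lie in $G$, so $|w|_G\ge b$ throughout. Run Lemma~\ref{lem:mmw} with $\zeta=1/10$ and the vectors $\psi_i-\psi_j$. In round $t$ let $y_i=J_t\psi_i$ and $y^*=J_t\psi^*$. Then $\frac1N\sum_G\|y_i-y^*\|^2\le B$. Call $i$ \emph{central} if $\|y_i-y^*\|^2\le2B/b$. Central indices carry mass at least $b/2$.

\emph{Choosing a center.} Let $r$ be a large constant, and let $z$ be the coordinatewise weighted median of the $y_i$. If the mass at distance more than $3r$ from $z$ is below $b/4$, then a central point is within $3r$ of $z$. In that case $\|z-y^*\|\le4r$.

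Otherwise every ball of radius $r$ misses mass at least $b/4$. Indeed, suppose the ball around $y$ misses less, and recall $b\le|w|$. For each coordinate $l$, mass at least $|w|/4$ inside the ball has $|y_{i,l}-y_l|\ge|z_l-y_l|$. Summing over $l$ gives $\|z-y\|\le2r$, which puts us in the first case.

In this second case we guess. Reset $z=y_j$ for a uniform $j\in[N]$, and remove all points at distance more than $r$ from it. The guess is right if $j$ is central. Then again $\|z-y^*\|\le4r$, and the mass lost in $G$ is at most $4B/r^2\le\rho b/4$.

\emph{Downweighting.} Let $s_i=\|y_i-z\|^2$, so that $\frac1N\sum_Gs_i\le B':=2B+32r^2$. Replace $w_i$ by $w_i(1-as_i)_+$, for the least $a\ge0$ that makes $\frac1N\sum_iw_is_i\le\lambda/8$. This $a$ is found by sorting. As $a$ grows to this value, the total mass falls at rate at least $\lambda/8$, and the mass of $G$ at rate at most $B'$. The ratio is at most $\rho$ if $\lambda\ge8B'/\rho$.

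Now submit $M_t=V(w)$. It is a positive combination of the matrices $(\psi_i-\psi_j)(\psi_i-\psi_j)^\top$, so $\langle U_t,M_t\rangle\le1.1\lambda/8$. By monotonicity and item 1, the final weights have $V(w)\preceq\lambda I/2$.

After $O(\log N)$ such passes, $V(w')\preceq O(1)I$. For a unit vector $e$, summing over $G$ gives $b\langle e,\bar\psi-\psi^*\rangle^2\le2e^\top V(w')e+2B=O(1)$.

In the first mode take $z=0$, use the uncentered matrix in place of $V$, and sketch the $\psi_i$ themselves. No guess is needed.
\end{proof}

\section{Proof of Lemma~\ref{lem:reg}}

Standardize $\nu$. Tikhomirov~\cite[Corollary 2]{Tik18} proved the following. Let $Y\in\R^D$ be centered and isotropic, with all one-dimensional sixth moments $O(1)$, and let $N\ge2D$. Then with probability $1-1/D$, the second moment matrix of $N$ samples differs from $I$ in spectral norm by $O(\max_i\|Y_i\|^2/N+\sqrt{D/N})$. Apply this to $\phi(X)$ times a random sign. With probability $1-1/d$ we have $\max_i\|\phi(X_i)\|^2=O((d+\log N)^m)$. This gives (R1).

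Consider sets $E\cap\{\tilde s>\theta\}$, where $\tilde s$ is a sum of a constant number of squares. They are defined by $O(1)$ inequalities of degree at most two in $O(d^m)$ parameters. So their VC dimension is $O(d^m)$~\cite{GJ95}, and $\nu_N$ and $\nu$ agree on all of them within $\xi/3$. This includes (R2).

For general $s=\|A\phi\|^2$, let $\tilde s=\|\Xi A\phi\|^2$, where $\Xi$ is a normalized Gaussian matrix with $O_\xi(1)$ rows. At each point, $\tilde s$ is within a factor $\sqrt{1+\xi}$ of $s$, except with probability $\xi/3$. Compare $\nu_N$ and $\nu$ on $E\cap\{\tilde s>\sqrt{1+\xi}\,\theta\}$ and average over $\Xi$. This gives (R3). \qed

\section{Proof of Lemma~\ref{lem:dir}}

Project all points on $W^\perp$, and let $A(w)=|I_C|^{-1}\sum_iw_i\phi(x_i)\phi(x_i)^\top$. By (R1) and Lemma~\ref{lem:transfer}, the first mode of \textsc{Filter} applies. Start it from the indicator of $I_C$, with $\rho=\delta/4$. It returns $w$ with $A(w)\preceq O(1)I$, and removes weight at most $\delta|I_C|/4$ from $G$.

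\paragraph{The algorithm}
Put $L=16C_0/\delta^2$. Run Lemma~\ref{lem:mmw} with the vectors $\phi(x_i)$. In round $t$ define
\begin{gather*}
s_t=\|J_t\phi\|^2,\qquad V_t=\Var_\gamma s_t,\qquad\theta_t=1+\delta/4+LV_t,\qquad w_{t,i}=w_i\mathbf 1\{s_t(x_i)\le\theta_t\},\\
\Gamma_t=\E_\gamma[(s_t-1)\phi\phi^\top],\qquad M_t=A(w_t)-L\Gamma_t .
\end{gather*}
At the end, choose $t$ uniformly and $g\sim\gamma$, and output the direction of $\nabla s_t(g)$.

We have $\E_\gamma s_t=1$. By hypercontractivity, $V_t$ and $\|\Gamma_t\|$ are $O_m(1)$. So $\|M_t\|\le\lambda$ for a constant $\lambda$.

\paragraph{Few inliers are lost}
For small $\xi$ we have $\theta_t/(1+\xi)\ge1+\delta/8+LV_t/2$. Apply (R3), and then Chebyshev's inequality with~\eqref{eq:cell} for $f=s_t-1$:
\[
\frac{|\{i\in G\cap I_C:s_t(x_i)>\theta_t\}|}{|I_C|}\le\frac{C_0V_t}{(\delta/8+LV_t/2)^2}+\frac\xi{p_C}\le\frac{4C_0}{\delta L}+\frac\xi{p_C}\le\frac\delta2 .
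\]
So the average $\bar w$ of the $w_t$ has lost weight at most $\delta|I_C|$ on $G\cap I_C$.

\paragraph{The correction cancels the threshold}
Item 2 of Lemma~\ref{lem:mmw} gives $\langle U_t,A(w_t)\rangle\le(1+\zeta)\theta_t$. Item 3 gives
\[
\langle U_t,\Gamma_t\rangle=\E_\gamma[(s_t-1)\,\phi^\top U_t\phi]\ge V_t-\zeta\sqrt{V_t}.
\]
The terms $LV_t$ cancel, so $\langle U_t,M_t\rangle\le1+\delta/4+O(L\zeta)$. For a small enough constant $\zeta$, item 1 yields
\begin{equation}\label{eq:dom}
A(\bar w)\preceq(1+\delta/2)I+\frac L{t_0}\sum_t\Gamma_t .
\end{equation}

\paragraph{Extracting a direction}
If $v$ is not tame, then $\bar w$ violates the second condition of tameness for some $q$ with $\E_\gamma q^2=1$. Evaluate~\eqref{eq:dom} at the Hermite coefficient vector of $q(v\cdot x)$. Outliers contribute nonnegative terms on the left, so
\[
\frac1{t_0}\sum_t\E_\gamma[(s_t-1)\,q(v\cdot x)^2]\ge\frac\delta{2L}.
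\]
Each term is $O_m(1)$. Hence a fraction $\Omega_m(\delta/L)$ of the terms are at least $\delta/(4L)$.

For such $t$ let $f(z)=\E_\gamma[s_t\mid v\cdot x=z]$. Cauchy--Schwarz gives $\Var_\gamma f=\Omega_m(\delta^2/L^2)$. By the Jensen and Poincar\'e inequalities, $\E_\gamma(\partial_vs_t)^2\ge\E_\gamma f'^2\ge\Var_\gamma f$. By Paley--Zygmund, $(\partial_vs_t(g))^2$ exceeds half its mean with probability $\Omega_m(1)$. On the other hand, $\E_\gamma\|\nabla s_t\|^2\le2mV_t=O_m(1)$. By Markov's inequality, with probability $\Omega_m(1)$ we also have $\|\nabla s_t(g)\|^2=O_m(1)$. Then $(u\cdot v)^2=\Omega_m(\delta^2/L^2)$. These bounds depend only on $m,C_0,\delta$.

\paragraph{Runtime}
A product with $A(w_t)$ costs $O(\cT)$. The polynomial $s_t$ is a sum of logarithmically many squares $f^2$. To compute $V_t$, or to multiply $\Gamma_t$ by the coefficient vector of a polynomial $h$, it suffices to find the Hermite coefficients of $f^2h$ up to degree $m$.

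By Wick's formula, these are combinations of $O_m(1)$ contractions of three tensors of order at most $m$, with at most $m$ free indices. Such a contraction has at most $2m$ distinct indices, so it costs $O(d^{2m})=O(Nd^m)$. For $m=2$ the contractions are products and traces of $d\times d$ matrices and vectors. They cost $O(d^3)=O(Nd)$. \qed

\section{Proof of Theorem~\ref{thm:one}}

\paragraph{Pruning}
Pick two random indices $i,j$ and let $\ell=\|x_i-x_j\|$. By (R1), and by (R2) along the top eigenvector of $\Sigma$, the following holds with constant probability. Both points are within $O(\sqrt{\tr\Sigma})$ of $\mu$, and $\ell=\Omega(\|\Sigma\|^{1/2})$.

Let $w_0$ be the indicator of a ball around $x_i$ whose radius is a large multiple of $\sqrt d\,\ell$. Then $|w_0|_G\ge3\alpha/4$. Every distribution on this ball has covariance at most $\Lambda\Sigma$, where $\Lambda=O(d^2\kappa)$. Put $\rho=\alpha/4$ and $b=\alpha/2$.

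\paragraph{One round}
Suppose $|w_t|_G-\rho|w_t|\ge b$. Let $\mu_t,H_t$ be the mean and covariance of the data under $w_t$. By (R2), $H_t$ is nonsingular. Standardize $\cN(\mu_t,H_t)$.

For every unit $e$, Chebyshev's inequality shows that the slab $|e\cdot x|^2\le2/b$ contains at least $bN/2$ clean points. By~\eqref{eq:slab}, $\|\mu\|$ and $\|\Sigma\|$ are $O(1)$. So $(X,XX^\top)$ has covariance $O(1)I$, and by (R1) the second mode of \textsc{Filter} applies. It returns $w_{t+1}$, which keeps the invariant. In the present coordinates,
\[
\|\mu_{t+1}-\mu\|\le R_0,\qquad\|H_{t+1}-\Sigma\|_F\le R_0,\qquad R_0=O(1).
\]
Weights only decrease, so all rounds together make at most $4/b$ guesses. They are all right with probability at least $(b/2)^{4/b}$.

If $H_{t+1}$ has at most $r_1$ eigenvalues below $1/16$, raise them to $1/16$ and output the result with mean $\mu_{t+1}$. Here $r_1$ is a constant chosen below. Then $\nu$ is $16(R_0+\sqrt{r_1})$-close to the output. The output covariance is at most $H_t+H_{t+1}\preceq2\Lambda\Sigma$.

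\paragraph{The number of rounds}
Let $\Psi(H)=\sum_i\log_2^+(\lambda_i/4)$, where $\lambda_i$ are the eigenvalues of $\Sigma^{-1}H$. For $H=H_t$ put $\Upsilon=\sum_i\min\{1,\log_2^+(\lambda_i/4)\}$. The matrix $H'=\Sigma+H_t/4$ has relative eigenvalues $1+\lambda_i/4$, so $\Psi(H')\le\Psi(H_t)-\Upsilon$.

In the present coordinates, $H_{t+1}\preceq H'+R_0\Pi$ for a projection $\Pi$ of rank at most $16R_0^2$. Adding $R_0\Pi$ to $H'$ decreases no relative eigenvalue. It increases $\log_2\det$ by at most $K_0=16R_0^2\log_2(1+4R_0)$. Hence
\[
\Psi(H_{t+1})\le\Psi(H_t)-\Upsilon+K_0 .
\]
Suppose we do not stop. By the Hoffman--Wielandt inequality, $\Sigma$ has at least $r_1-256R_0^2$ eigenvalues below $1/8$. Each contributes $1$ to $\Upsilon$. Choose $r_1$ so that this forces $\Upsilon\ge2K_0+1$. Also $\Upsilon\ge\Psi(H_t)/\log_2\Lambda$. So $\Psi(H_t)\ge1$, and $\Psi$ shrinks by a factor $1-1/(2\log_2\Lambda)$. As $\Psi(H_0)\le d\log_2\Lambda$, we stop within $O(\log\Lambda\cdot\log(d\log\Lambda))$ rounds. \qed

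\section{Proof of Theorem~\ref{thm:two}}

\subsection{Finding one thin direction}

\begin{lemma}\label{lem:thin}
Let $\alpha>\alpha_k$. For constants $R,\omega>0$ there are $\sigma>0$ and an algorithm with runtime $\Ot(\cT)$ that does the following. If $\nu$ is $R$-close to $\gamma$ and $\lambda_{\min}(\Sigma)\le\sigma^2$, then with probability $\Omega(1)$ it outputs a unit vector $u$ and a number $t$ with $\E(u\cdot X-t)^2\le\omega^2$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector with $v^\top\Sigma v\le\sigma^2$. Put $\delta=(\alpha-\alpha_k)/6$ and $s_0=\omega/(4\sqrt{1+R})$. Start from any unit $u$. Write $v=au+sv'$ with $v'\perp u$ a unit vector, and suppose $s\ge s_0$. We show how to reduce $s$.

By (R1), an interval of constant length contains $u\cdot X_i$ for all but $\delta N$ clean points. Cut it into $n=O(1/\sigma)$ intervals of length $\sigma$. These define cells for $W=\operatorname{span}(u)$. On the cell $C$ with left endpoint $z$, put $t_C=(v\cdot\mu-az)/s$. Then
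\[
|v'\cdot x-t_C|\le(|v\cdot(x-\mu)|+\sigma)/s_0\qquad\text{for }x\in C.
\]
Suppose $v'$ were $\delta$-tame on every cell with $p_C\ge\delta/n$. Testing with $q_{t_C}$ from Lemma~\ref{lem:chris} gives, for each such cell,
\[
(1+\delta)\alpha_k|I_C|\ge|G\cap I_C|-\delta|I_C|-O_k(1)\sum_{i\in G\cap I_C}|v'\cdot x_i-t_C| .
\]
Sum over these cells and use (R1). We get $\alpha_k+\delta\ge\alpha-3\delta-O_k(\sigma/s_0)$. This is false for a small enough $\sigma\le\omega/4$.

So $v'$ is not tame on some cell with $p_C\ge\delta/n$. By Lemma~\ref{lem:transfer}, this cell satisfies~\eqref{eq:cell} with a constant $C_0$. Run \textsc{Direction} on a random cell of mass at least $\delta/n$. With constant probability it returns $u'\perp u$ with $(u'\cdot v')^2\ge c$. The squared distance from $v$ to $\operatorname{span}(u,u')$ is then at most $(1-c)s^2$. Replace $u$ by a random unit vector in this plane. Since $s\ge s_0$, with constant probability $s^2$ shrinks by a factor $1-c/2$.

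Perform $O(1)$ such steps and output a random iterate. With constant probability it has $s<s_0$, and then $u\cdot X$ has standard deviation at most $\omega/2$. Choose $t$ uniformly in $[-R-1,R+1]$. It is within $\omega/2$ of $u\cdot\mu$ with constant probability.
\end{proof}

\subsection{Shrinking across many scales}

We must apply Lemma~\ref{lem:thin} about $\log\Lambda$ times, without letting the number of candidates or the closeness parameter grow. We do this with a low-rank analogue of the minimum volume ellipsoid~\cite{Rou85}.

Let $\nu$ be $R$-close to $\gamma$. Then $\Sigma$ has at most $r=\lceil4R^2\rceil$ eigenvalues below $1/2$. For an affine map $F:\R^d\to\R^r$ with linear part $A$, define its \emph{cylinder} to be $\{\|F(x)\|\le1\}$, and let $\val F=\ln\det(I+A^\top A)$.

If the cylinder contains $\alpha^2N/16$ clean points, then~\eqref{eq:slab} applied to each coordinate gives $\E\|F(X)\|^2\le E_0$, for a constant $E_0$. Call $F$ \emph{valid} if this last inequality holds. A valid map has $\|A\|_F^2\le\Lambda E_0$, so $0\le\val F\le O(\log\Lambda)$.

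Let $\nu_F$ be the Gaussian with density proportional to $\exp(-(\|x\|^2+\|F(x)\|^2)/2)$. Its covariance is $H_F=(I+A^\top A)^{-1}$, and we call its mean $\mu_F$. The matrix $H_F^{-1}\Sigma$ has the same spectrum as $\Sigma+\Sigma^{1/2}A^\top A\Sigma^{1/2}$. Also $\|H_F^{-1/2}(\mu-\mu_F)\|^2\le\|\mu\|^2+\|F(\mu)\|^2$. So for every valid $F$, the distribution $\nu$ is $R'$-close to $\nu_F$, with $R'=R+E_0+1$.

Choose $\rho$ with $2\rho^2(E_0+1)=\alpha/2$, and let $K_1=2r\ln(1/\rho)$. Choose $\omega$ with $\ln(1+\omega^{-2})\ge2K_1+\ln(2E_0+3)$. Let $\sigma$ be given by Lemma~\ref{lem:thin} for $R'$ and $\omega$.

\paragraph{The algorithm}
Keep a list of maps, initially just the zero map. In each round, every $F$ in the list produces children. One child is $\rho F$. The others come from $O(\log(d\log\Lambda))$ runs of Lemma~\ref{lem:thin} with $\nu_F$ standardized. For each output $(u,t)$:
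\begin{enumerate}
\item append to $F$ the coordinate $(u^\top H_F^{-1/2}(x-\mu_F)-t)/\omega$;
\item project the result onto the top $r$ left singular vectors of its linear part;
\item multiply by $\rho$.
\end{enumerate}
Scan all children in order of decreasing value. Keep a child if its cylinder contains at least $\alpha N/4$ data points outside the cylinders already kept. The kept children form the new list, which has size at most $4/\alpha$. After $O(\log\Lambda)$ rounds, output $\nu_F$ for a random member of the list of a random round.

\paragraph{Analysis}
Call a child $F'$ \emph{safe} if $\E\|F'(X)\|^2\le\rho^2(E_0+1)$. By (R1), its cylinder contains at least $\alpha N/2$ points of $G$. If it is not kept, then $\alpha N/4$ of these points lie in earlier cylinders, one of which contains $\alpha^2N/16$ of them. In both cases the new list has a valid member of value at least $\val F'$.

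Let $F$ be the valid member of largest value. The child $\rho F$ is safe and has value at least $\val F-K_1$. Call the round \emph{good} if $\Sigma\succeq\sigma^2H_F$. In a good round, $\nu_F$ is $O(1)$-equivalent to $\nu$.

In any other round, some run of Lemma~\ref{lem:thin} succeeds with high probability, and its child is safe. Step 1 raises the value by exactly $\ln(1+\omega^{-2})$. Let $A'$ be the linear part after step 1, and let $s$ be its $(r+1)$-st singular value. If $s>0$, the row space of $A'$ contains a unit vector $e$ with $e^\top\Sigma e\ge1/2$. Hence $s^2/2\le\tr(A'\Sigma A'^\top)\le E_0+1$. So step 2 loses at most $\ln(2E_0+3)$, and step 3 loses at most $K_1$. The child has value at least $\val F+K_1$.

Thus the largest valid value falls by at most $K_1$ in a good round, and rises by at least $K_1$ in any other round. It stays in $[0,O(\log\Lambda)]$. If the number of rounds is a large multiple of $\log\Lambda$, at least a third of them are good. \qed

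\section{Proof of Theorem~\ref{thm:three}}

Let $\nu$ be $R$-close to $\gamma$ with $\Sigma\succeq I/R$ and $R\ge1$. Put $\beta=\beta_m(\eps+\eta)$. We choose constants in the following order.
\begin{itemize}
\item $\delta$ is a small multiple of $\eta/R$.
\item $C_0=C_1/\delta$, where $C_1=C_1(m,R)$ is defined below, and $c=c(m,C_0,\delta)$ is from Lemma~\ref{lem:dir}.
\item The number of stages $n$ is large in terms of $R,\beta,\delta,c$.
\item $B$ is large and $h$ is small in terms of $n,R,\delta$.
\end{itemize}

\subsection{The algorithm}
Start with $W=\{0\}$. At each of $n$ stages, identify $W$ with $\R^r$ and cut $[-B,B]^r$ into cubes of side $h$. Let $n_W$ be the number of resulting cells. Round $(1+\delta)p_C+\delta/n_W$ up to a multiple $\tilde p_C$ of $\delta/n_W$. Then $Z=\sum_C\tilde p_C\le1+3\delta$. Let $Q$ be uniform on each cube, with mass $\tilde p_C/Z$.

Suppose $\cF=\cF_m(Q,\eps+\eta)$ contains a matrix with spectrum in $[1/R,1+R]$. By compactness, the set of matrices within distance $\beta$ of all of $\cF$ is nonempty. It is convex, and invariant under $z\mapsto-z$. So it contains a block diagonal matrix $S_Q\oplus s_Q$. The estimate of this stage is $S_Q\oplus s_QI_{W^\perp}$. If $\cF$ contains no such matrix, the estimate is $I$.

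There are only $O(1)$ possible distributions $Q$, so these choices form a finite table that is fixed in advance. Every estimate is positive definite and at most $C_2\Sigma$, where $C_2=e^\beta R(1+R)$.

To finish the stage, run \textsc{Direction} on the cell of a random data point, and add its output to $W$. If the point is in no cell, or its cell has $p_C<\delta/n_W$, add any direction.

Repeat the whole process $O(\log d)$ times and output the average of all estimates. The time is $\Ot(\cT)$.

\subsection{Most stages are good}
Let $M=[\,\Sigma-I\ \ \mu\,]$, a $d\times(d+1)$ matrix with $\|M\|_F^2\le2R^2$. Let $V\subseteq W^\perp$ be the span of the left singular vectors of $\Pi_{W^\perp}M$ with singular value at least $\delta$. Call the stage \emph{good} if, for every unit $v\in V$, the cells on which $v$ is not $\delta$-tame have $\sum p_C\le3\delta$.

We first check~\eqref{eq:cell} for most cells. Given $X_W=y$, the vector $X_{W^\perp}$ is Gaussian. Its covariance is a Schur complement of $\Sigma$, within Frobenius distance $R+R^3$ of $I$. Its mean is affine in $y$, with linear part of Frobenius norm at most $R^2$, and equals $\mu_{W^\perp}$ at $y=\mu_W$. By Lemma~\ref{lem:transfer},
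\[
\E[f(X_{W^\perp})^2\mid X_W=y]\le\Lambda_0(y)\,\E_\gamma f^2,\qquad\text{where }\E\Lambda_0(X_W)\le C_1(m,R).
\]
A cell that violates~\eqref{eq:cell} has $p_C<\E[\Lambda_0\mathbf 1_C]/C_0$. So such cells have total mass at most $\delta$. The same is true of the cells with $p_C<\delta/n_W$.

Now take a stage that is not good, and a vector $v\in V$ that shows this. With probability at least $\delta$, Lemma~\ref{lem:dir} applies to $v$ and the chosen cell. So with probability at least $\delta c$, the new direction has $(u\cdot v)^2\ge c$. Then $\|\Pi_{W^\perp}M\|_F^2$ falls by $\|M^\top u\|^2\ge c\delta^2$. This quantity never increases. Hence the expected number of stages that are not good is at most $2R^2/(c^2\delta^3)$, independently of $n$.

\subsection{Good stages are accurate}

\begin{lemma}\label{lem:feasible}
At a good stage, for every unit $v\perp W$, the covariance of $(X_W,v\cdot X)$ lies in $\cF_m(Q,\eps+\eta)$.
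\end{lemma}

\begin{proof}
First let $v\in V$, and let $\nu'$ be the law of $(X_W,v\cdot X)$. On each cell where $v$ is tame, take the weights $w_i$ from the definition. Give weight zero to all other points, and to points with $|v\cdot x_i|>B$. By (R1), for large $B$ at most $\delta N$ clean points project outside $[-B,B]^{r+1}$. So $|w|\ge1-\eps-5\delta$.

Cut $[-B,B]$ into intervals of length $h'\le h$. With the cubes, they cut $[-B,B]^{r+1}$ into boxes. Spread the mass $w_i/N$ of each point uniformly over its box, and call the resulting measure $\pi$. Over each cube, $\pi$ is the product of the uniform distribution with a measure $\pi_C$ on $[-B,B]$. For $h'$ small in terms of $B,n_W,\delta$, tameness gives
\[
\int q^2\,d\pi_C\le\Big((1+\delta)p_C+\frac\delta{2n_W}\Big)\E_\gamma q^2<\tilde p_C\,\E_\gamma q^2\qquad(q\ne0,\ \deg q\le m).
\]
By Lemma~\ref{lem:complete}, there is a positive measure $\pi'_C$ such that $\pi_C+\pi'_C$ has the moments of $\tilde p_C\gamma$ up to degree $2m$. Let $P$ have marginal $Q$, and conditional law $(\pi_C+\pi'_C)/\tilde p_C$ over each cube. Its density is a bounded multiple of that of $Q\times\gamma$. So $P$ is an extension of $Q$, and $P\ge\pi/(1+3\delta)$.

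The measure $\pi$ comes from clean points. By (R2), each box has $\pi$-mass at most its $\nu'$-mass plus $\xi$. Since $\Sigma\succeq I/R$, for small $h$ averaging $\nu'$ over the boxes changes it by at most $\delta$ in $L^1$. For small $\xi$ we get $\int\min(\pi,\nu')\ge1-\eps-7\delta$. Therefore $\dtv(P,\nu')\le\eps+10\delta$.

The same comparison without the last coordinate, with weight one on all points of $G$, shows that $Q$ is within $\eps+10\delta$ of the law of $X_W$.

For general $v$, write $v=a_1v_1+a_2v_2$ with unit vectors $v_1\in V$ and $v_2\perp W+V$. Then $\|M^\top v_2\|\le\delta$. Replacing $v_2\cdot X$ by an independent standard Gaussian $g$ changes the mean of $X$ by at most $\delta$, and its covariance by at most $2\delta$ in Frobenius norm. So it changes the law of $X$ by $O(R\delta)$ in total variation.

Take the extension built for $v_1$ and replace $z$ by $a_1z+a_2g$. If $a_1=0$, take $Q\times\gamma$. The result is again an extension of $Q$. Its distance from the law of $(X_W,v\cdot X)$ is at most $\eps+O(R\delta)\le\eps+\eta$.
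\end{proof}

Every vector lies in $W+\operatorname{span}(v)$ for some unit $v\perp W$. On this space the estimate restricts to $S_Q\oplus s_Q$. By Lemma~\ref{lem:feasible}, the estimate of a good stage is therefore within distance $\beta$ of $\Sigma$.

Let $f$ be the fraction of stages, over all repetitions, that are not good. The average satisfies
\[
(1-f)e^{-\beta}\Sigma\preceq\widehat\Sigma\preceq(e^\beta+fC_2)\Sigma .
\]
For large $n$ we have $\E f\le\eta/(4C_2)$. By Hoeffding's inequality, $f\le\eta/(2C_2)$ with probability $1-1/d$. Then $\Delta(\widehat\Sigma,\Sigma)\le\beta+\eta$. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Let $P$ be a distribution of $(y,z)$ with $y\sim Q$ and $\chi^2=\chi^2(P,Q\times\gamma)<\infty$. Suppose the conditional moments of $z$ are Gaussian up to degree $j$. For a unit $v\in\R^{d-r}$, define $P_v$ on $\R^r\times\R^{d-r}$ by letting $(y,v\cdot x)\sim P$, with the remaining coordinates independent and standard. Let $P_0=Q\times\gamma$ and $\ell_v=dP_v/dP_0-1$.

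Then $\ell_v=\sum_{i>j}a_i(y)h_i(v\cdot x)$, where $\sum_i\E a_i^2=\chi^2$. In $L^2(P_0)$ this gives $|\langle\ell_v,\ell_{v'}\rangle|\le\chi^2|v\cdot v'|^{j+1}$. Let $v,v'$ be independent and uniform, and let $p$ be even. For any query $f$, Cauchy--Schwarz gives
\[
\E_v\langle f,\ell_v\rangle^p=\langle f^{\otimes p},\E_v\ell_v^{\otimes p}\rangle\le\big(\E\langle\ell_v,\ell_{v'}\rangle^p\big)^{1/2}\le\chi^p\Big(\frac{(j+1)p}{d-r}\Big)^{(j+1)p/4}.
\]
Let $a<(j+1)/2$, and take $p\approx2d^c$ with $c$ small. By Markov's inequality, $|\langle f,\ell_v\rangle|>d^{-a/2}$ has probability at most $2^{-p}$.

Now run an algorithm with $2^{d^c}$ queries, answering each one according to $P_0$. With probability $1-o(1)$ over $v$, all these answers are legal for $P_v$. This holds simultaneously for any fixed finite family of distributions $P$ with the same $Q$.

\paragraph{Part 1}
Choose $Q$ with $\rad\cF_m(Q,\eps)>b$. Balls for $\Delta$ are compact, so a finite subset of $\cF_m(Q,\eps)$ is contained in no ball of radius $b$. Take the corresponding extensions $P$, with $j=2m$. Each $P_v$ is within $\eps$ of a Gaussian with constant condition number.

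If the algorithm succeeded with probability $1-o(1)$, then for some $v$ one output would be within $b$ of all their covariances. Its restriction to $\R^r+\operatorname{span}(v)$ contradicts the choice of the subset.

\paragraph{Part 2}
We may take $\alpha=\alpha_k$. On polynomials of degree at most $2k+1$, consider the quadratic form
\[
B_\sigma(f)=\E_\gamma f^2-\alpha_k\E_{\cN(0,\sigma^2)}f^2=B_0(f)-\tfrac12\alpha_k\sigma^2(f^2)''(0)+O(\sigma^4).
\]
Since $h_{2k+1}(0)=0$, Cauchy--Schwarz shows that $B_0$ is positive semidefinite, with kernel spanned by $q_0$. The polynomial $q_0$ is even, $q_0(0)=1$, and $q_0''(0)=-\alpha_k\sum_{i\le2k}i\,h_i(0)^2<0$. So the $\sigma^2$ term is positive on the kernel, and $B_\sigma$ is positive definite for all small $\sigma>0$.

By Lemma~\ref{lem:complete}, there is a distribution $P^\sigma\ge\alpha_k\cN(0,\sigma^2)$ with finite $\chi^2$ and Gaussian moments up to degree $4k+2$. After symmetrization the moments agree up to degree $j=4k+3$.

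Take $r=0$ and any number $n$ of widely separated values of $\sigma$. A matrix can have bounded error along $v$ for at most one of them. So on some instance, a list of bounded size succeeds with probability $O(1/n)+o(1)$. \qed

\section{Proof of Theorem~\ref{thm:curve}}

Throughout, $P$ is an extension of $Q$, and $\nu$ is the law of a Gaussian $(Y,Z)$ with covariance $\Sigma$ and $\dtv(P,\nu)\le\eps$.

\subsection{Large $m$}
The extension $Q\times\gamma$ shows that $\beta_m\ge\beta_\infty$. For the other bound we use the Chebyshev--Markov--Stieltjes inequalities~\cite[Section 2.5]{Akh65}. They imply that a distribution with Gaussian moments up to degree $2k$ has distribution function within $1/K(t,t)\le\alpha_k$ of the Gaussian one at $t$.

Consider the set where the density of $Q\times\gamma$ exceeds that of $\nu$. Each of its sections at fixed $y$ is an interval or the complement of one. So $P$ and $Q\times\gamma$ give it the same mass up to $2\alpha_k$. Thus $\dtv(Q\times\gamma,\nu)\le\eps+2\alpha_k$, which proves part 1.

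\subsection{The breakdown point}
If $\eps\ge1/2$, take $Q$ to be an even mixture of two Gaussians with very different variances. If $\eps\ge1-\alpha_k$, take $r=0$ and the distributions $P^\sigma$ of Appendix~\ref{app:lower}. In both cases $\beta_m(\eps)=\infty$.

Now let $\eps<\eps_m$. By Chebyshev's inequality under $P$, we have $\nu(|Z|\le2)\ge1/4$. So $\E Z^2=O(1)$. Let $t(y)=\E[Z\mid Y=y]$ and $\sigma^2=\Var(Z\mid Y)$. By Lemma~\ref{lem:chris}, the function $\min\{1,q_{t(y)}(z)^2\}$ has mean at most $\alpha_k$ under $P$, and at least $1-O(\sigma)$ under $\nu$. Hence $\sigma=\Omega(1-\eps-\alpha_k)$.

It follows that $\Sigma$ is at bounded distance from $\Sigma_Y\oplus1$. Any two choices of $\nu$ have $Y$-marginals within total variation distance $2\eps<1$, so their matrices $\Sigma_Y$ are at bounded distance. This proves part 2.

\subsection{Small $\eps$}
Put $L=\ln(1/\eps)$. For $n\in\{m-1,m\}$ let $T_n$ be the Chebyshev polynomial, and let
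\[
g(x)=\frac{1-T_n(1-2x)}{2n^2}=\sum_{i=1}^nc_ix^i,\qquad c_1=1 .
\]
On $[0,1]$ we have $0\le g\le n^{-2}$. On all of $[0,\infty)$ we have $g\ge0$ if $n$ is odd, and $g\le n^{-2}$ if $n$ is even. Let $\mathrm{He}_j$ be the monic Hermite polynomials. As a polynomial in $x=z^2/(2L)$, the function $(2L)^{-i}\mathrm{He}_{2i}(z)$ is monic and tends to $x^i$ coefficientwise.

\paragraph{Upper bound}
Write $P=\nu-\pi_-+\pi_+$, where $\pi_\pm$ are positive measures of mass at most $\eps$ and $\pi_-\le\nu$. Let $Z\sim\cN(\mu_Z,1+\theta)$. Fourth moments of $z$ are bounded under both $P$ and $\nu$, so $\mu_Z$ and $\theta$ are $O(\sqrt\eps)$. Therefore $\E\,\mathrm{He}_2(Z)=\theta+O(\eps)$, and $\E\,\mathrm{He}_{2i}(Z)=O(\eps)$ for $i\ge2$.

The polynomial $f=\sum_ic_i(2L)^{1-i}\mathrm{He}_{2i}$ has mean zero under $P$. Hence
\[
\theta+O(\eps)=\int f\,d\pi_--\int f\,d\pi_+ .
\]
For fixed $a>0$, the region $x>1+a$ contributes $o(\eps)$ to $\int|f|\,d\nu$. Letting $a\to0$, the first integral lies between $-o(\eps L)$ and $(2n^{-2}+o(1))\eps L$. Also $f\ge-o(L)$ everywhere if $n$ is odd, and $f\le(2n^{-2}+o(1))L$ everywhere if $n$ is even. Let $n_o$ and $n_e$ be the odd and even members of $\{m-1,m\}$. We obtain
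\begin{equation}\label{eq:interval}
-(2n_e^{-2}+o(1))\,\eps L\le\theta\le(2n_o^{-2}+o(1))\,\eps L .
\end{equation}

Next, $\int z^2d\pi_-=O(\eps L)$, so $\E_Pz^2=1$ forces $\int z^2d\pi_+=O(\eps L)$. Thus $\int|z|\,d\pi_\pm=O(\eps\sqrt L)$. For each $e$, the function $z\operatorname{sign}(e\cdot(y-\E Y))$ has mean zero under $P$. So the correlation of $Z$ with $e\cdot Y$ is $O(\eps\sqrt L)$.

Finally, the matrices $\Sigma_Y$ for different $\nu$ are within $O(\eps)$ of each other. Center a ball at $\Sigma_Y\oplus(1+\theta_0)$, where $\theta_0$ is the midpoint of~\eqref{eq:interval}. Radius $(n_o^{-2}+n_e^{-2}+o(1))\eps L$ covers $\cF_m(Q,\eps)$, uniformly in $Q$.

\paragraph{Lower bound}
We attain both ends of~\eqref{eq:interval} with $r=0$. Let $0=x_0<\dots<x_n=1$ be the points where $|T_n(1-2x)|=1$. Lagrange interpolation gives numbers $a_l$, of sign $(-1)^{l+1}$, with $p'(0)=\sum_la_lp(x_l)$ whenever $\deg p\le n$.

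Let $\tau=(-1)^{n+1}n^{-2}\sum_la_l\delta_{x_l}$. Taking $p=1$ and $p=g$ shows that its positive and negative parts both have mass $1$. Taking monomials, and then $p=x^{n+1}-\prod_l(x-x_l)$, gives
\[
\int x\,d\tau=\frac{(-1)^{n+1}}{n^2},\qquad\int x^i\,d\tau=0\quad(2\le i\le n),\qquad\int x^{n+1}d\tau>0 .
\]
Fix a small $a>0$. Multiply the nodes and the weights of $\tau$ by $1-a$. If $n=m-1$, cancel the $m$-th moment with a negative atom of mass $O(B^{-m})$ at a large constant $B$. This changes the lower moments by $O(1/B)$.

Replace each atom at $x$ by the uniform measure of the same mass on $\{z:0\le|z|-\sqrt{2Lx}\le1\}$. Call the result $\tau'$, and put
\[
\theta=(-1)^{n+1}(1-a)^2\,\frac{2\eps L}{n^2},\qquad P=\cN(0,1+\theta)-\eps\tau' .
\]
The odd moments of $P$ vanish. Its even moments up to degree $2m$ are Gaussian exactly when
\[
(2L)^{-i}\int\mathrm{He}_{2i}\,d\tau'=\frac{(2i-1)!!\,\theta^i}{\eps(2L)^i}\quad(1\le i\le m),\qquad\int d\tau'=0 .
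\]
These equations hold up to errors $O(1/B)+o(1)$. Correct them by adding signed masses at $m+1$ fixed nodes $x\in(0,1)$, spread in the same way. The linear system for these masses tends to a Vandermonde system, so they are $O(1/B)+o(1)$. For large $B$ and small $\eps$, both parts of $\tau'$ then have mass at most $1$.

The positive part of $\tau'$ sits at nodes $x<1$. There the Gaussian density is $\eps^{x+o(1)}$, which is much larger than $\eps$. So $P$ is a probability distribution. It has finite $\chi^2$ and is within $\eps$ of $\cN(0,1+\theta)$. Using both values of $n$ and letting $a\to0$ proves part 3. \qed

\end{document}
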